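\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,booktabs,algorithm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\tr{\operatorname{tr}}
\def\one{\mathbf 1}

\title{\sf The polynomial-time threshold of compressed sensing\\ with unit-norm columns is $\delta_{2k}=3/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Basis pursuit denoising stably recovers all $k$-sparse signals when the restricted isometry constant satisfies $\delta_{2k}<1/\sqrt2$. Global minimizers of nonconvex models do so whenever $\delta_{2k}<1$. For measurement matrices with unit-norm columns, we determine how much of this gap efficient algorithms can close. For every $\delta<3/4$, we give a deterministic polynomial-time algorithm for stable recovery under $\delta_{2k}\le\delta$; this result is unconditional. For every $\delta>3/4$, we show that no such algorithm exists, even a randomized one, assuming the conjectured hardness of detection below the spectral threshold in the spiked Wishart model. Neither $\ell_1$ minimization nor its standard iteratively reweighted version attains the threshold. Our algorithm is a search of bounded depth over a semidefinite relaxation, and its analysis rests on a new restricted isometry inequality proved by nonlinear Gaussian rounding.
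\end{abstract}

\section{Introduction}

A central task in compressed sensing is to estimate a vector $x\in\R^n$ with at most $k$ nonzero entries from data $b\in\R^m$ with $\|Ax-b\|\le\sigma$. The standard convex model is
\begin{equation}\label{bp}
\min_{z\in\R^n}\ \|z\|_1\qquad{\rm s.t.}\qquad\|Az-b\|\le\sigma .
\end{equation}
Its guarantees are usually expressed through the restricted isometry constant $\delta_s$ of \cite{CT}, the least number such that $\big|\|Av\|^2-\|v\|^2\big|\le\delta_s\|v\|^2$ for all $s$-sparse $v$. Cand\`es \cite{C08} showed that \eqref{bp} has error $O(\sigma)$ if $\delta_{2k}<\sqrt2-1$. A series of improvements ended with the condition $\delta_{2k}<1/\sqrt2$ of Cai and Zhang \cite{CZ}, which is sharp for \eqref{bp} over general matrices \cite{DG}. We know of no published polynomial-time method with a weaker requirement on $\delta_{2k}$ alone.

Nonconvex models promise more. Exhaustive search over supports needs only $\delta_{2k}<1$, and so does global $\ell_p$ minimization for small $p$ \cite{WLZ}. In practice such models are handled through sequences of convex subproblems, as in the reweighted $\ell_1$ method \cite{CWB} and the doubly reweighted algorithm of Sun and Pong \cite{SP}, which is the starting point of this work. The guarantee in \cite{SP} is that accumulation points are stationary. This leaves open how much of the advantage of nonconvex models can be obtained efficiently, by reweighting or by any other means. We study the following setting.

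\begin{assumption}\label{ass}
The matrix $A\in\R^{m\times n}$ has unit-norm columns and satisfies $\delta_{2k}\le\delta$. The vector $x$ is $k$-sparse and $\|Ax-b\|\le\sigma$.
\end{assumption}

An algorithm achieves \emph{stable recovery at level $\delta$} if, for some constant $C_\delta$, it maps every rational input $(A,b,k,\sigma)$ satisfying Assumption~\ref{ass} to a $k$-sparse $\hat x$ with $\|\hat x-x\|\le C_\delta\sigma$. A randomized algorithm must do so with probability at least $2/3$.

\begin{center}
\fbox{\em At which levels $\delta$ is stable recovery possible in polynomial time?}
\end{center}

We show that the threshold is $3/4$. Theorem~\ref{thm:alg} gives a deterministic polynomial-time algorithm for each $\delta<3/4$. Theorem~\ref{thm:hard} excludes all polynomial-time algorithms for each $\delta>3/4$, under the conjecture on the spiked Wishart model put forward in \cite{BKW}. Proposition~\ref{prop:l1} shows that \eqref{bp} and the reweighted method of \cite{CWB} already fail at $\delta=0.735$, so a different algorithm is needed.

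The idea is as follows. For $\delta<3/4$, a spurious solution of small $\ell_1$ norm must place a noticeable part of its mass on $O(k)$ coordinates. Such solutions exist, but we show that they cannot be accompanied by a high-dimensional Gaussian family of almost-null vectors of $A$ that covers those coordinates. A semidefinite relaxation supplies such a family unless its covariance is small or has a large eigenvalue. A large eigenvalue is dealt with by guessing one bit about $x$, and boundedly many guesses suffice.

Several tools come from earlier work. Averaging over sparse vectors goes back to Maurey and underlies the analysis in \cite{CZ}. Gaussian rounding after the removal of global correlation comes from approximation algorithms \cite{BRS,RT}, and our potential argument is of the kind used in weak regularity and boosting \cite{TTV}. Negative spikes were used for sample complexity lower bounds in sparse regression in \cite{KKMR,BDT}. Other hardness results for sparse regression \cite{ZWJ,GVV,LMW} concern ill-conditioned matrices or the asymptotic dependence on the condition number, and do not locate a threshold for $\delta_{2k}$. The main new ingredient is Proposition~\ref{prop:key}.

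Our results have the following limits. The lower bound is conditional and concerns noisy data. The algorithm has very large constants and is not meant for practical use. We do not settle the endpoint $\delta=3/4$, or the threshold for matrices whose columns are not normalized.

Section~\ref{sec2} contains a sampling lemma. Section~\ref{sec3} presents the algorithm and reduces its analysis to Proposition~\ref{prop:key}, which is proved in Section~\ref{sec4}. The two negative results are in Section~\ref{sec5}.

\section{Notation and preliminaries}\label{sec2}

We write $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, $\circ$ for the entrywise product, and $t_\pm=\max\{\pm t,0\}$. The indicator vector of a set $S$ is $\one_S$, and $v_S=v\circ\one_S$. The letter $g$ denotes a standard Gaussian variable, with tail $Q(t)=\mathbb P(g>t)$. The letter $C$ denotes absolute constants that may change from line to line. We put
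\[
G=A^TA,\qquad \Delta(v)=\|Av\|^2-\|v\|^2 .
\]
For unit-norm columns the quadratic form $\Delta$ has zero diagonal, which has the following consequences.

\begin{lemma}\label{lem:sample}
Suppose that $A$ has unit-norm columns and $\delta_{2k}\le\delta$.
\begin{enumerate}[{\rm (i)}]
\item For every $N\ge2k$, we have $\delta_N\le\delta(N-1)/(2k-1)$.
\item Let $v\in\R^n$ and $\pi\in[0,1]^n$, with $\pi_i>0$ whenever $v_i\ne0$. Put $e(\pi)=(\sum_i\pi_i-2k)_+$. Then
\[
|\Delta(v)|\le\delta\Big(1+\frac3{\sqrt k}+\frac{2e(\pi)}k\Big)\sum_{i:\,v_i\neq0}\frac{v_i^2}{\pi_i}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i): Let $v$ have exactly $N\geq 2k$ nonzero entries, and let $I$ be a uniformly random $2k$-subset of its support. Then $\E\Delta(v_I)=\frac{2k(2k-1)}{N(N-1)}\Delta(v)$ and $\E\|v_I\|^2=\frac{2k}N\|v\|^2$. The claim follows.

(ii): Let $\beta_i$ be independent Bernoulli variables with means $\pi_i$. Put $N=\sum_i\beta_i$ and $\tilde v_i=\beta_iv_i/\pi_i$, with $\tilde v_i=0$ if $v_i=0$. Since $\E\Delta(\tilde v)=\Delta(v)$, item (i) gives
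\[
|\Delta(v)|\le\delta\sum_{i:\,v_i\ne0}\frac{v_i^2}{\pi_i}\Big(1+\frac{\E[(N-2k)_+\mid\beta_i=1]}{2k-1}\Big).
\]
With $e=e(\pi)$, the conditional expectation is at most $1+\E(N-2k)_+\le1+e+\sqrt{2k+e}\le3\sqrt k+2e$.
\end{proof}

\section{A polynomial-time algorithm below $3/4$}\label{sec3}

We first recover a signal of nearly unit norm to small constant accuracy, and then iterate.

\subsection{A bounded search over a semidefinite relaxation}

Let $k\le n$, fix a rational $\eta\in(0,1/10]$, and put $\epsilon=\eta^2$. Consider triples $Y=(z,X,p)$, where $z,p\in\R^n$ and $X\in\R^{n\times n}$ is symmetric, with inner product $\langle Y,Y'\rangle=z^Tz'+\tr(XX')+p^Tp'/k$. Let $\mathfrak F$ be the compact convex set of triples satisfying
\begin{equation}\label{sdp}
\begin{gathered}
X\succeq zz^T,\qquad\tr X\le1,\qquad p\in[0,1]^n,\qquad\textstyle\sum_ip_i\le k,\qquad z_i^2\le p_iX_{ii}\ \ \forall i,\\
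G\circ X\preceq\tfrac74\,I\circ X,\qquad\tr(GX)-2b^TAz+\|b\|^2\le\epsilon^2 .
\end{gathered}
\end{equation}
In this subsection, $A$ has unit-norm columns and $\delta_{2k}\le3/4$, and $x$ is a $k$-sparse vector with support $S$ such that
\begin{equation}\label{promise}
1-\epsilon\le\|x\|^2\le1,\qquad\|Ax-b\|\le\epsilon/2 .
\end{equation}
Then $Y^*=(x,xx^T,\one_S)$ belongs to $\mathfrak F$. The constraint on $G\circ X$ holds because $\lambda^T(G\circ xx^T)\lambda=\|A(\lambda\circ x)\|^2$.

Given $Y\in\mathfrak F$, define
\begin{equation}\label{Sigma}
\Sigma_0=X-zz^T,\qquad\Sigma=\Sigma_0+\eta\,{\rm Diag}(z\circ z)+\tfrac\eta nI,\qquad s_i=\sqrt{\Sigma_{ii}} .
\end{equation}
Compute a vector $y$ with $\|y\|\le1$ and $y^T\Sigma_0y\ge\lambda_{\max}(\Sigma_0)-\epsilon$. Put $\psi_i=\eta z_i^2/s_i^2$ and $\psi_i'=\min\{1,\eta kX_{ii}\}$. The five \emph{tests} of $Y$ are
\[
(z,0,0),\qquad(y,0,0),\qquad(0,yy^T,0),\qquad(0,0,\psi),\qquad(0,0,\psi').
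\]
Each has norm at most one; for the fourth, note that $s_i^2\ge\eta X_{ii}$ gives $\psi_i\le p_i$. We call $Y$ \emph{calibrated} if $|\langle W,Y^*-Y\rangle|\le\epsilon$ for each of its tests $W$. Finally, $\Pi(Y)$ denotes a point of $\mathfrak F$ within distance $\epsilon^2/100$ of the projection of $Y$ onto $\mathfrak F$.

\begin{algorithm}[h]
\caption{Search for a calibrated point, with input $(A,b,k,\eta)$}\label{alg}
{\bf Step 0.} Set $\mathcal L_0=\{\Pi(0)\}$ and $J=\lceil8/\epsilon^2\rceil$.

{\bf Step 1.} For $j=0,\dots,J-1$, set $\mathcal L_{j+1}=\{\Pi(Y\pm\epsilon W):\ Y\in\mathcal L_j,\ W\text{ a test of }Y\}$.

{\bf Step 2.} Return the list of the $z$-components of all points of $\mathcal L_0\cup\dots\cup\mathcal L_J$.
\end{algorithm}

\begin{remark}[Running time]\label{rem:time}
The number of points generated depends only on $\eta$. All constraints in \eqref{sdp} can be written as linear matrix inequalities. Under \eqref{promise}, they hold with inverse-polynomial slack at $(1-t)Y^*+t\,(0,\frac1{2n}I,\frac k{2n}\one)$ for $t=\epsilon^2/8$. Hence the ellipsoid method \cite{GLS} computes $\Pi$ within a polynomial time bound. On inputs violating \eqref{promise}, we stop any call that exceeds this bound and return an empty list.
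\end{remark}

\begin{lemma}\label{lem:cal}
Under \eqref{promise}, Algorithm~\ref{alg} generates a calibrated point.
\end{lemma}
\begin{proof}
We have $\|\Pi(0)-Y^*\|^2\le4$. Suppose that $\|Y-Y^*\|\le2$ and $Y$ is not calibrated. For some test $W$ and some sign, $\|Y\pm\epsilon W-Y^*\|^2\le\|Y-Y^*\|^2-\epsilon^2$. Exact projection does not increase the distance to $Y^*$, and the error in $\Pi$ adds at most $\epsilon^2/2$ to its square. Thus, along some branch, the squared distance drops by $\epsilon^2/2$ per step until a calibrated point is reached. This takes at most $J$ steps.
\end{proof}

The next proposition is the source of the constant $3/4$. It is proved in Section~\ref{sec4}.

\begin{proposition}[Main inequality]\label{prop:key}
Let $A$ have unit-norm columns and $\delta_{2k}\le\delta\le3/4$. Let $|S|\le k$, $h\in\R^n$ and $\varepsilon\in(0,1]$, and let $\Sigma\succeq0$ have positive diagonal entries $s_i^2$. Suppose that:
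\begin{enumerate}[{\rm (i)}]
\item $\|h\|\le2$, $\tr\Sigma\le2$ and $\max\{\|Ah\|^2,\tr(G\Sigma),\|\Sigma\|_F\}\le\varepsilon$;
\item $\sum_{i\notin S}h_i^2/s_i^2\le k$;
\item $\lambda^T(G\circ\Sigma)\lambda\le\frac74\sum_i\lambda_i^2(s_i^2+h_i^2)$ for every $\lambda$ that vanishes on $S$.
\end{enumerate}
Then
\[
\big(\tfrac74-\delta\big)\|h_S\|^2\le\sum_{i\notin S}s_i^2+C\big(\varepsilon^{1/4}+k^{-1/2}\big).
\]
\end{proposition}

\begin{proposition}\label{prop:approx}
Let $K=\lceil(1+\eta)k\rceil$. Suppose that \eqref{promise} holds and $\delta_{2K}\le\delta<3/4$. Then every calibrated $(z,X,p)\in\mathfrak F$ satisfies
\[
\|x-z\|^4\le\frac{C(\eta^{1/4}+k^{-1/2})}{3/4-\delta}.
\]
\end{proposition}
\begin{proof}
Put $h=x-z$ and $S'=S\cup\{i:\eta kX_{ii}>1\}$. Then $|S'|\le K$, and $h_i=-z_i$ outside $S'$. We check the hypotheses of Proposition~\ref{prop:key} for the matrix $\Sigma$ in \eqref{Sigma}, with $(K,S',4\eta)$ in place of $(k,S,\varepsilon)$.

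The second and third tests give $y^T\Sigma_0y\le(y^Tx)^2+\epsilon-(y^Tz)^2\le3\epsilon$. Hence $\|\Sigma_0\|_F^2\le\lambda_{\max}(\Sigma_0)\tr\Sigma_0\le4\epsilon$. The last constraint in \eqref{sdp} reads $\tr(G\Sigma_0)+\|Az-b\|^2\le\epsilon^2$. Since $\Sigma-\Sigma_0$ is a nonnegative diagonal matrix of trace at most $2\eta$, hypothesis (i) follows.

From $z_i^2\le p_iX_{ii}$ we get $(1-p_i)z_i^2\le p_is_i^2$. The fourth test therefore gives (ii):
\[
\sum_{i\notin S}\frac{z_i^2}{s_i^2}\le\sum_i(1-p_i)\frac{z_i^2}{s_i^2}+\frac{\epsilon k}\eta\le(1+\eta)k .
\]
Since $G\circ zz^T\succeq0$ and $G_{ii}=1$, we have $G\circ\Sigma\preceq\frac74I\circ X+(\Sigma-\Sigma_0)\preceq\frac74I\circ(\Sigma+zz^T)$. This gives (iii).

We next bound the variances. By the fifth test and then the first,
\begin{gather*}
\sum_{i\notin S'}X_{ii}\le\sum_i(1-p_i)X_{ii}+\eta\le\tr\Sigma_0+\eta,\\
\tr\Sigma_0\le\|x\|^2+\epsilon-\|z\|^2=\|h\|^2+2z^Th+\epsilon\le\|h\|^2+3\epsilon .
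\end{gather*}
Consequently $\sum_{i\notin S'}s_i^2\le\sum_{i\notin S'}(X_{ii}-h_i^2)+2\eta\le\|h_{S'}\|^2+4\eta$. Proposition~\ref{prop:key} now yields
\[
(\tfrac34-\delta)\|h_{S'}\|^2\le C(\eta^{1/4}+k^{-1/2}).
\]
Finally, $\sum_{i\notin S'}h_i^2=z_{S'}^Th_{S'}-z^Th\le\|h_{S'}\|+\epsilon$. Thus $\|h\|^2\le3\|h_{S'}\|+\epsilon$, and the claim follows.
\end{proof}

\subsection{Stable recovery}

\begin{theorem}[Recovery below $3/4$]\label{thm:alg}
For every $\delta<3/4$, there is a deterministic polynomial-time algorithm that achieves stable recovery at level $\delta$. In particular, it returns $x$ exactly when $\sigma=0$.
\end{theorem}
\begin{proof}
Fix a rational $\gamma\in(0,1/10]$ with $\delta'=(1+10\gamma)\delta<3/4$, and put $k'=\lfloor(1+\gamma)k\rfloor$. If $\eta\le\gamma$ and $k\ge1/\gamma$, then $K=\lceil(1+\eta)k'\rceil\le(1+4\gamma)k$, so $\delta_{2K}\le\delta'$ by Lemma~\ref{lem:sample}(i). By Lemma~\ref{lem:cal} and Proposition~\ref{prop:approx}, we can fix $\eta$ and $k_0$, depending only on $\delta$, with the following property. For $k\ge k_0$, Algorithm~\ref{alg} with sparsity $k'$ lists a vector within $\sqrt\gamma/160$ of any $k'$-sparse signal satisfying \eqref{promise}.

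If $k<k_0$, least squares over all supports has error at most $4\sigma$. If $n\le2k$, ordinary least squares followed by truncation to the $k$ largest entries has error at most $8\sigma$. We exclude these cases, and first suppose that $\sigma>0$.

We maintain a $k$-sparse $\hat x$ and a rational $R\ge\|A\hat x-b\|$, starting from $\hat x=0$ and $R=\|b\|_1$. Restricted isometry gives $\|x-\hat x\|\le2(R+\sigma)$. If $R\le20\sigma/\epsilon$, we return $\hat x$. Otherwise $\|x-\hat x\|\le4R$, and we halve $R$ as follows.

Let $\bar x$ retain the entries of $\hat x$ of magnitude greater than $4R/\sqrt{\gamma k}$. At most $\gamma k$ of them lie outside the support of $x$. Thus $x-\bar x$ is $k'$-sparse, and $\|x-\bar x\|\le8R/\sqrt\gamma$. For each scale
\[
t=\tfrac R{10}(1+\tfrac\epsilon2)^j\le16R/\sqrt\gamma,\qquad j=0,1,\dots,
\]
run Algorithm~\ref{alg} on $(A,(b-A\bar x)/t,k',\eta)$. Take as candidates $\bar x$ and all the resulting vectors $\bar x+tz$. Their number depends only on $\delta$.

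Some candidate is within $R/10$ of $x$. Indeed, if $\bar x$ is not, one of the scales satisfies $\|x-\bar x\|\le t\le(1+\epsilon/2)\|x-\bar x\|$. For this scale $(x-\bar x)/t$ satisfies \eqref{promise}, and the error is at most $t\sqrt\gamma/160\le R/10$.

Truncate every candidate to its $k$ largest entries, which at most doubles its distance to $x$, and round the entries to multiples of $\sigma/n$. One of the results has residual at most $\sqrt{7/4}\,R/5+2\sigma\le R/2$. We take the one with the least residual as the new $\hat x$.

There are $O(\log(2+\|b\|_1/\sigma))$ halvings, and the rounding keeps all encoding lengths polynomial. By Remark~\ref{rem:time}, the total time is polynomial.

If $\sigma=0$, the nonzero entries of $x$ solve a rational linear system of full column rank. Their magnitudes are therefore at least $2^{-L}$, with $L$ polynomial in the input size. Running the above procedure with noise level $2^{-L}/(3C_\delta)$ identifies the support, and solving the linear system gives $x$.
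\end{proof}

\section{Proof of the main inequality}\label{sec4}

We start with some motivation. Suppose that $Ah=0$, that $h$ equals one on a set $S$ of size $k$, and that its remaining part $w\ge0$ has $\ell_1$ norm $k$. Split $h=U+V$ with $U=h_S+w/3$ and $V=2w/3$, so that $\|AU\|=\|AV\|$. If the entries of $w$ are small, Lemma~\ref{lem:sample}(ii) applied to both sides gives, up to lower-order terms,
\[
(1-\delta)k\le\tfrac13\delta k+\tfrac13\|w\|^2 .
\]
Without the last term, this would force $\delta\ge3/4$. To remove that term we add random fluctuations to $U$ and $V$, which are functions of a Gaussian vector that $A$ nearly annihilates. Their nonlinear parts are identical and cancel in $\E\|AU\|^2-\E\|AV\|^2$, while their linear parts increase $\E\|U\|^2-\E\|V\|^2$. The following scalar inequality shows that this can be done for entries of all sizes at once.

\subsection{A scalar inequality}

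For $r\in(0,1/2]$, put $\mu=\frac13+r$ and $\nu=\frac{1-r}3$. For $w\ge0$, define
\[
v_r(w)=\begin{cases}
w-\frac w2\sqrt{w/r}&\text{if }r\le\frac13\text{ and }w\le r,\\
r/2&\text{if }r\le\frac13\text{ and }w>r,\\
\max\{v_{1/3}(w),(r-\frac13)w\}&\text{if }r>\frac13 .
\end{cases}
\]
This function is continuous in $r$. It satisfies $v_r(w)\le r/2$ for $r\le1/3$, and $v_{1/2}(w)\ge w/6$.

A \emph{profile} is a pair of measurable functions with $0\le\phi(t),\chi(t)\le20(1+|t|)$, such that $\phi-\chi$ is linear and
\[
\E\phi(g)=\E\chi(g)=\tfrac12,\qquad F:=(\E\,g\phi(g))^2-(\E\,g\chi(g))^2\in(0,1].
\]

\begin{lemma}\label{lem:scalar}
For each $r\in(0,1/2]$, there are a profile and a number $c\in[0,1]$ with the following property. Let $w\ge0$ and $v=v_r(w)$. There is a number $a$ with $0\le a\le\min\{2v,2(w-v),1\}$ such that the quantities
\begin{gather*}
U=w-v+a\big(\phi(g)-\tfrac12\big),\qquad V=v+a\big(\chi(g)-\tfrac12\big),\\
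f=a\sqrt F,\qquad D=\tfrac34\E\big[U(U-\mu)_++V(V-\nu)_+\big]
\end{gather*}
satisfy, for every $s>0$,
\begin{equation}\label{scalar}
\Big(\frac r3-r^2\Big)w+(w-2v)(r-w)-f^2+D+\frac74\Big(1+\frac{w^2}{s^2}\Big)(f-cs)^2\le\frac14\Big(s-\frac ws\Big)^2 .
\end{equation}
\end{lemma}

The bounds on $a$ imply $U,V\ge0$ and $a\le w$.

\begin{proof}
{\bf Step 1: the case $r>1/3$.} Take $a=c=0$ and any profile, for instance one from Step 2. Then $U=w-v$ and $V=v$. We show that the left-hand side of \eqref{scalar} is nonpositive. Its first term is $-r(r-\frac13)w\le0$.

If $w\le1/3$, then $w/2\le v\le1/6\le\nu$. So $D=0$ and $(w-2v)(r-w)\le0$.

If $w>1/3$ and $U\le\mu$, then $w\le1$, since otherwise $U\ge5w/6>\mu$. Hence $v=1/6$ and $D=0$. Moreover, $(w-\frac13)(r-w)\le\frac14(r-\frac13)^2\le r(r-\frac13)w$.

If $U>\mu$, then $U>2/3$ and $V\le\max\{1,w\}/6$, so $V\le U/4$. The left-hand side is at most
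\[
r(U-V)+V^2-U^2+\tfrac34(U^2-\mu U+V^2)\le\tfrac14(7V^2-U^2)+(r-\tfrac34\mu)U\le0 .
\]

{\bf Step 2: the profile for $r\le1/3$.} Take $(\theta,\tau,F,B,M)$ from the row of Table~\ref{tab} that contains $r$. Put
\[
H=\frac{1/2-\theta/\sqrt{2\pi}}{Q(\tau)},\qquad\phi_0(t)=\theta t_++H\one_{t>\tau},\qquad\chi_0(t)=\theta t_-+H\one_{t>\tau}.
\]
Both functions have Gaussian mean $1/2$, their difference is $\theta t$, and
\[
F_0:=(\E\,g\phi_0(g))^2-(\E\,g\chi_0(g))^2=2\theta He^{-\tau^2/2}/\sqrt{2\pi}.
\]
The table shows that $F\le F_0$. Thus $\phi=\frac12+\sqrt{F/F_0}\,(\phi_0-\frac12)$ and $\chi=\frac12+\sqrt{F/F_0}\,(\chi_0-\frac12)$ form a profile with the tabulated value of $F$. Define
\begin{gather*}
c=(1-B^{-1})\sqrt{Fr},\qquad\Phi=(B-1)F,\qquad\tau'=(\mu/r-H)/\theta,\\
B_0=\frac74\Big(\frac1{1-7c^2}+\frac r{1-7Fr^2}\Big),\qquad
\zeta=\frac{7Fr\max\{B^{-1},1-B^{-1}\}^2}{4(1-7Fr^2)},\\
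\omega=\frac34\Big[\Big(\theta^2+\frac{H\theta}{\tau'}\Big)Q(\tau')+\theta^2Q\Big(\frac\nu{r\theta}\Big)\Big].
\end{gather*}
In every row, $7c^2<1$, $7Fr^2<1$ and $\frac12\le H\le\nu/r<\mu/r$. The quantities $B_0$, $\zeta$ and $\omega$ increase with $r$ within a row, so it suffices to evaluate them at the right endpoint.

\begin{table}[h]
\centering\small
\caption{Exact parameters (left) and the resulting bounds on each interval (right).}\label{tab}
\medskip
\setlength{\tabcolsep}{4pt}
\begin{tabular}{lccccc|cccccc}
\toprule
$r\in$&$\theta$&$\tau$&$F$&$B$&$M$&$H\le$&$F_0\ge$&$B_0\le$&$\zeta\le$&$\omega\le$&$\Phi/B\ge$\\
\midrule
$(0,.018]$&$2/3$&2.2&.790&1.82&.020&16.84&.7961&1.818&.008&.0001&.3559\\
$(.018,.04]$&$2/3$&1.85&.699&1.91&.015&7.279&.6993&1.903&.014&.0017&.3330\\
$(.04,.07]$&$2/3$&1.5&.604&2.03&.012&3.504&.6049&2.020&.020&.0004&.3064\\
$(.07,.12]$&$2/3$&1.1&.500&2.25&.012&1.726&.5010&2.232&.035&.0008&.2777\\
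$(.12,.2]$&$2/3$&0.6&.379&2.60&.009&0.854&.3791&2.582&.057&.0093&.2332\\
$(.2,1/3]$&$.42$&0&.222&3.00&.005&0.665&.2228&2.979&.070&.0077&.1480\\
\bottomrule
\end{tabular}
\end{table}

The entries on the right require only values of the normal distribution. In the order of the rows, $Q(\tau)$ equals $.0139034$, $.0321568$, $.0668072$, $.1356661$, $.2742531$, $.5$ to seven decimals, and $\tau'$ is at least $4.02$, $3.08$, $3.38$, $3.07$, $2.71$, $3.17$. Reading off the table, and using the left endpoint of each interval in \eqref{c1}, we obtain $B_0\le B$, $\Phi\le2/3$, $\zeta\le1/12$ and
\begin{gather}
\tfrac13-r+\omega+M\le\Phi/B,\label{c1}\\
8(2\Phi-1)^3\le27\Phi^2M,\label{c2}\\
\tfrac{49}{36}\Phi+\zeta+\zeta^2/(4M)\le1.\label{c3}
\end{gather}
We choose
\[
a=w\sqrt{w/r}\quad\text{if }w\le r,\qquad a=\tfrac13(5r-2w)_+\quad\text{if }w>r .
\]
This satisfies the required bounds, and also $a\le\min\{r,\sqrt{rw}\}$. For $w=0$, inequality \eqref{scalar} follows from $7c^2<1$. Assume from now on that $w>0$.

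{\bf Step 3: a bound on $D$.} We claim that
\begin{equation}\label{Dbound}
D\le\omega rw\qquad\text{for }w\le5r/2 .
\end{equation}
For $t>0$ we have $\E\,g(g-t)_+=Q(t)$, and hence $\E(g-t)_+\le Q(t)/t$. Together with $H\le\nu/r$, this gives
\[
\tfrac34\E\big[\phi_0(\phi_0-\mu/r)_++\chi_0(\chi_0-\nu/r)_+\big]\le\omega .
\]
The integrand defining $D$ is convex in $(U,V)$ and vanishes on $[0,\mu]\times[0,\nu]$. This rectangle contains $(r/2,r/2)$, so the pair $(r\phi,r\chi)$ has $D\le\omega r^2$. For $w=r$ this is the pair $(U,V)$. For other $w\le5r/2$,
\[
(U,V)=\tfrac ar(r\phi,r\chi)+(1-\tfrac ar)P,\qquad
P=\begin{cases}\big(0,\ ry^2/(1+y+y^2)\big)&\text{if }w=ry^2,\ 0<y<1,\\(2r,\ r/2)&\text{if }w>r.\end{cases}
\]
In both cases $P$ lies in the rectangle. Hence $D\le\omega ra\le\omega rw$.

{\bf Step 4: eliminating $s$.} Write $s=u\sqrt w$ and $q=f-c\sqrt w$. Then
\begin{align*}
(1+w^2/s^2)(f-cs)^2&=\big(q-c\sqrt w\,(u-1)\big)^2+w\big(q-f(1-1/u)\big)^2,\\
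(s-w/s)^2&\ge w(u-1)^2+w(1-1/u)^2 .
\end{align*}
If $7\beta^2<1$, the maximum over $t$ of $7(q-\beta t)^2-t^2$ is $7q^2/(1-7\beta^2)$. We apply this with $\beta=c$ and with $\beta=f$. The last term on the left of \eqref{scalar}, minus the right-hand side, is then at most
\[
\frac74\Big(\frac1{1-7c^2}+\frac w{1-7f^2}\Big)q^2\le Bq^2+\zeta w(w-r)_+ .
\]
Here we used $f^2\le Fr^2$ and $B_0\le B$, as well as $|q|\le\sqrt{Frw}\max\{B^{-1},1-B^{-1}\}$, which follows from $0\le f\le\sqrt{Frw}$. By the choice of $c$,
\[
-f^2+Bq^2=\Phi\,(a-\sqrt{rw})^2-(\Phi/B)\,rw .
\]
In view of \eqref{c1}, it remains to prove that
\[
E:=-Mrw+(w-2v)(r-w)+\Phi\,(a-\sqrt{rw})^2+\zeta w(w-r)_++(D-\omega rw)\le0 .
\]

{\bf Step 5: three ranges of $w$.} If $w=ry^2$ with $0<y\le1$, then \eqref{Dbound} gives
\[
\frac E{rw}\le-M+(1-y)^2(1+y)\big(\Phi(1+y)-1\big)\le-M+2\max_{t\ge0}t^2(2\Phi-1-\Phi t).
\]
The right-hand side equals $-M+8(2\Phi-1)_+^3/(27\Phi^2)$, which is nonpositive by \eqref{c2}.

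If $w=r+d$ with $0<d\le3r/2$, then $(w-2v)(r-w)=-d^2$ and $0\le\sqrt{rw}-a\le7d/6$. By \eqref{Dbound} and \eqref{c3},
\[
E\le-Mr^2+\zeta rd-\big(1-\tfrac{49}{36}\Phi-\zeta\big)d^2\le0 .
\]

If $w=r+d$ with $d>3r/2$, then $a=0$, $V=r/2\le\nu$ and $U=d+r/2$. Since $\mu\ge2r$, we have $D\le\frac34(d+\frac r2)(d-\frac{3r}2)$. Therefore
\[
E\le(\zeta-\tfrac14)d^2+(\Phi+\zeta-\tfrac34)rd+(\Phi-\tfrac9{16})r^2\le-\tfrac16d^2+\tfrac5{48}r^2\le0.\qedhere
\]
\end{proof}

\subsection{Gaussian rounding}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We write $\mathcal R$ for any quantity bounded by $C(\varepsilon^{1/4}+k^{-1/2})$. After changing signs of coordinates simultaneously in $A$, $h$ and $\Sigma$, we may assume that $h\ge0$. Put $\ell=k^{-1}\sum_{i\notin S}h_i$. By (ii) and the Cauchy--Schwarz inequality, $k\ell^2\le\tr\Sigma\le2$.

Suppose first that $k\ell^2\le\sqrt\varepsilon$. Apply Lemma~\ref{lem:sample}(ii) to $h$, with $\pi_i=1$ on $S$ and $\pi_i=\min\{1,h_i/\ell\}$ elsewhere (zero if $\ell=0$). We get
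\[
\varepsilon\ge\|h\|^2-\tfrac34(1+3/\sqrt k)(\|h\|^2+k\ell^2).
\]
So $\|h\|^2\le\mathcal R$, and the conclusion holds. Assume from now on that $k\ell^2>\sqrt\varepsilon$.

{\bf Step 1: two random vectors.} For $i\notin S$, put $w_i=h_i/\ell$ and $\bar s_i=s_i/\ell$, so that $\sum_{i\notin S}w_i=k$. The sum $\sum_{i\notin S}v_r(w_i)$ tends to zero as $r\downarrow0$ and is at least $k/6$ at $r=1/2$. By continuity, we can fix $r\in(0,1/2]$ such that the numbers $v_i=v_r(w_i)$ satisfy
\begin{equation}\label{balance}
\sum_{i\notin S}v_i=(1-\mu)k,\qquad\sum_{i\notin S}(w_i-v_i)=\mu k .
\end{equation}
Take the profile and the number $c$ from Lemma~\ref{lem:scalar}, and let $a_i,f_i,D_i$ be the quantities associated with $w_i$. Since $\phi-\chi$ is linear, we can write
\[
\phi(g)=\tfrac12+\phi_1g+N(g),\qquad\chi(g)=\tfrac12+\chi_1g+N(g),\qquad F=\phi_1^2-\chi_1^2,
\]
with one and the same function $N$, orthogonal to $1$ and $g$.

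Let $\xi\sim\mathcal N(0,\Sigma)$, $g_i=\xi_i/s_i$, $\kappa=r/3$ and $c'=c\sqrt F/\phi_1$. Note that $|c'|\le c$. Define
\[
\begin{array}{lll}
U_i=(1+\kappa)h_i+c'\xi_i,&V_i=-\kappa h_i,&i\in S,\\[2pt]
U_i=\ell\big[w_i-v_i+a_i(\phi(g_i)-\frac12)\big],\quad&V_i=\ell\big[v_i+a_i(\chi(g_i)-\frac12)\big],\quad&i\notin S.
\end{array}
\]
Then $\E U+\E V=h$. Outside $S$, we have $0\le U_i,V_i\le Ch_i(1+|g_i|)$.

{\bf Step 2: restricted isometry.} On $S$, put $\pi^U_i=1$ and $\pi_i^V=\kappa/\nu\le1$. Outside $S$, put
\[
\pi_i^U=\min\{1,U_i/(\mu\ell)\},\qquad\pi_i^V=\min\{1,V_i/(\nu\ell)\}.
\]
By \eqref{balance} and the identity $\kappa+1-\mu=2\nu$,
\[
e(\pi^U)\le\frac1\mu\Big|\sum_{i\notin S}a_i(\phi(g_i)-\tfrac12)\Big|,\qquad
e(\pi^V)\le\frac1\nu\Big|\sum_{i\notin S}a_i(\chi(g_i)-\tfrac12)\Big| .
\]
The Hermite expansion gives $|{\rm Cov}(\phi(g_i),\phi(g_j))|\le|\E g_ig_j|\,{\rm Var}\,\phi(g)$, and likewise for $\chi$. Using $a_i\le w_i$, $\mu,\nu\ge1/6$ and (ii), we obtain
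\[
\E\big[e(\pi^U)^2+e(\pi^V)^2\big]\le\frac C{\ell^2}\sum_{i,j\notin S}|\Sigma_{ij}|\frac{h_ih_j}{s_is_j}\le\frac{Ck\|\Sigma\|_F}{\ell^2}\le Ck^2\sqrt\varepsilon .
\]
Outside $S$, we have $U_i^2/\pi_i^U=\mu\ell U_i+U_i(U_i-\mu\ell)_+$, and similarly for $V_i$. Hence $\sum_iU_i^2/\pi_i^U$ and $\sum_iV_i^2/\pi_i^V$ have $L^2$ norms at most $C(\|h\|^2+\tr\Sigma+k\ell^2)\le C$.

Apply Lemma~\ref{lem:sample}(ii) for each value of $\xi$, take expectations, and bound the error terms by the Cauchy--Schwarz inequality. Since $\delta\le3/4$, this gives
\begin{align}
\E\|AU\|^2&\ge(1-\delta)(1+\kappa)^2\|h_S\|^2+\sum_{i\notin S}\E\big[U_i^2-\tfrac34\mu\ell U_i-\tfrac34U_i(U_i-\mu\ell)_+\big]-\mathcal R,\label{low}\\
\E\|AV\|^2&\le(\kappa^2+\tfrac34\kappa\nu)\|h_S\|^2+\sum_{i\notin S}\E\big[V_i^2+\tfrac34\nu\ell V_i+\tfrac34V_i(V_i-\nu\ell)_+\big]+\mathcal R.\label{up}
\end{align}

{\bf Step 3: comparing the two energies.} Inequality \eqref{up} shows that $\|A\E V\|\le C$. Since $A\E U=Ah-A\E V$, it follows that $\|A\E U\|^2-\|A\E V\|^2\le\mathcal R$.

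For all $i,j$ we have $\E[\xi_iN(g_j)]=0$, because $\E[\xi_i\mid g_j]$ is a multiple of $g_j$. Thus the constant, linear and nonlinear parts of $U$ contribute separately to $\E\|AU\|^2$, and the same holds for $V$. The nonlinear parts are equal, so their contributions cancel in the difference. Put $\xi'_i=\ell a_ig_i$ outside $S$ and $\xi'_i=0$ on $S$. The linear parts contribute the expectation of
\begin{align*}
\|A(\phi_1\xi'+c'\xi_S)\|^2-\chi_1^2\|A\xi'\|^2
&=F\|A\xi'\|^2+2c\sqrt F\,(A\xi')^TA\xi_S+c'^2\|A\xi_S\|^2\\
&\le\|A(\sqrt F\xi'+c\,\xi_S)\|^2=\|cA\xi+A(\lambda\circ\xi)\|^2,
\end{align*}
where $\lambda_i=f_i/\bar s_i-c$ outside $S$ and $\lambda_i=0$ on $S$. Now $\E\|A\xi\|^2=\tr(G\Sigma)\le\varepsilon$, and (iii) gives
\[
\E\|A(\lambda\circ\xi)\|^2\le T:=\frac74\ell^2\sum_{i\notin S}\Big(1+\frac{w_i^2}{\bar s_i^2}\Big)(f_i-c\bar s_i)^2 .
\]
From $f_i\le\min\{w_i,1\}$ and (ii), we have $T\le C(\|h\|^2+k\ell^2+\tr\Sigma)\le C$. The cross term is therefore at most $C\sqrt\varepsilon$, and we conclude that
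\begin{equation}\label{compare}
\E\|AU\|^2-\E\|AV\|^2\le T+\mathcal R .
\end{equation}

{\bf Step 4: summation.} Put $\alpha=\frac14+\frac r{12}$. Direct expansion gives
\[
\tfrac14(1+\kappa)^2-\kappa^2-\tfrac34\kappa\nu=\alpha,\qquad\tfrac34\big(\mu^2+\nu(1-\mu)\big)=\alpha+r^2 .
\]
By \eqref{balance}, we also have $r^2k=\sum_{i\notin S}[(\frac r3-r^2)w_i+r(w_i-2v_i)]$. Outside $S$,
\[
\E[V_i^2-U_i^2]=-\ell^2\big[(w_i-2v_i)w_i+f_i^2\big].
\]
Combining these identities with \eqref{low}--\eqref{compare}, we find
\[
(\alpha+\tfrac34-\delta)\|h_S\|^2\le\alpha k\ell^2+\ell^2\sum_{i\notin S}\Big[\big(\tfrac r3-r^2\big)w_i+(w_i-2v_i)(r-w_i)-f_i^2+D_i\Big]+T+\mathcal R .
\]
Apply \eqref{scalar} with $s=\bar s_i$, and use $\alpha\ge1/4$. The right-hand side is at most
\[
\alpha\ell^2\Big[k+\sum_{i\notin S}\Big(\bar s_i^2-2w_i+\frac{w_i^2}{\bar s_i^2}\Big)\Big]+\mathcal R\le\alpha\sum_{i\notin S}s_i^2+\mathcal R,
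\]
where the last inequality uses $\sum_{i\notin S}w_i=k$ and (ii). Dividing by $\alpha\in[1/4,1]$ proves the proposition.
\end{proof}

\section{Sharpness of the threshold}\label{sec5}

\subsection{Hardness above $3/4$}

Fix $\rho\in(0,1/2)$ and let $N=\lceil n/2\rceil$. In the \emph{null model}, $Z\in\R^{N\times n}$ has independent $\mathcal N(0,I)$ rows. In the \emph{planted model}, we first draw $x\in\{0,1\}^n$ with independent Bernoulli$(\rho)$ entries. The rows of $Z$ are then independent $\mathcal N(0,\Gamma)$ vectors, where
\[
\Gamma=I-(1-\rho)uu^T,\qquad u=\frac{x-\rho\one}{\sqrt{n\rho(1-\rho)}} .
\]
On the event that this matrix is not positive semidefinite, which has probability $o(1)$, we use $\Gamma=I$.

\begin{conjecture}[Spiked Wishart hardness \cite{BKW}]\label{conj}
For each fixed $\rho$, no randomized polynomial-time algorithm distinguishes the two models with both error probabilities $o(1)$.
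\end{conjecture}

In the notation of \cite{BKW}, this is the case $\gamma=2$, $\beta=-(1-\rho)$, with an i.i.d.\ bounded prior of mean zero and variance one. It lies strictly below the spectral threshold $\beta^2=\gamma$. That paper predicts hardness throughout this regime and supports the prediction with a lower bound for low-degree polynomials. The general low-degree conjecture has counterexamples \cite{Mao}, and we assume only the specific statement above.

\begin{theorem}[Hardness above $3/4$]\label{thm:hard}
Suppose that Conjecture~\ref{conj} holds and $\delta>3/4$. Then no randomized polynomial-time algorithm achieves stable recovery at level $\delta$.
\end{theorem}
\begin{proof}
We may assume that $\delta<1$. Suppose that such an algorithm exists, with constant $C_\delta$. Let $\rho$ be a rational number that is sufficiently small in terms of $\delta$ and $C_\delta$. Given $Z$, put
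\[
k=\lceil\rho n+n^{2/3}\rceil,\qquad
A_0=\begin{bmatrix}Z/\sqrt N\\ \sqrt{3/(8k)}\,\one^T\end{bmatrix},\qquad
b=\begin{bmatrix}0\\ \sqrt{3k/8}\end{bmatrix},\qquad\sigma=\sqrt{3\rho k}.
\]
Let $A=A_0D^{-1}$, where $D$ is the diagonal matrix of column norms of $A_0$. All statements below hold with probability $1-o(1)$. They have enough slack to allow rounding of the data to rational numbers, with rational unit vectors as columns.

In both models $D=I+o(1)$ in operator norm. The singular values of an $N\times s$ standard Gaussian matrix, $s\le N$, lie within $\sqrt s+t$ of $\sqrt N$ with probability at least $1-2e^{-t^2/2}$ \cite[Chapter~9]{FR}. A union bound over supports therefore gives
\begin{equation}\label{gauss}
\big|\|Zv\|^2/N-v^T\Gamma v\big|\le C\sqrt{\rho\log(1/\rho)}\,\|v\|^2\quad\text{for all $2k$-sparse }v,
\end{equation}
where $\Gamma=I$ in the null model.

\emph{Planted model.} The support $S$ of $x$ satisfies $(1-o(1))k\le|S|\le k$. Let $v$ be $2k$-sparse, with $\alpha k$ nonzero entries in $S$, so that $\alpha\le1$. Put $s=x^Tv/\sqrt k$ and $t=(\one-x)^Tv/\sqrt k$. By \eqref{gauss} and the definition of $u$,
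\[
\|A_0v\|^2-\|v\|^2=\tfrac38(s+t)^2-s^2+O\big(\sqrt{\rho\log(1/\rho)}\big)\|v\|^2 .
\]
We have $\frac38(s+t)^2\le\frac34\|v\|^2$. For the other direction, use $s^2\le\alpha\|v_S\|^2$ and $t^2\le(2-\alpha)\|v-v_S\|^2$ to get
\[
s^2-\tfrac38(s+t)^2\le\tfrac23s^2-\tfrac12st\le\frac{10-\alpha}{12}s^2+\frac{3t^2}{4(2-\alpha)}\le\tfrac34\|v\|^2 .
\]
The first inequality is $(t+s/3)^2\ge0$, the second is the arithmetic--geometric mean inequality, and the third uses $\alpha(10-\alpha)\le9$. Thus $A$ satisfies $\delta_{2k}\le\delta$ when $\rho$ is small.

Next, $x^T\Gamma x=(1-(1-\rho)^2+o(1))k$, and the last entry of $A_0x-b$ is $o(\sqrt k)$. Hence $\|A(Dx)-b\|^2\le(2\rho+o(1))k\le\sigma^2$, and Assumption~\ref{ass} holds for the signal $Dx$. With probability at least $2/3$, the algorithm returns a $k$-sparse $\hat x$ with
\[
\|A\hat x-b\|\le(\sqrt2C_\delta+1)\sigma\le\sqrt k/4 .
\]

\emph{Null model.} For every $k$-sparse $v$, inequality \eqref{gauss} and $\one^Tv\le\sqrt k\|v\|$ give
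\[
\|A_0v-b\|^2\ge\tfrac12\|v\|^2+\tfrac38(\sqrt k-\|v\|)_+^2\ge\tfrac3{14}k .
\]
So no $k$-sparse $\hat x$ satisfies $\|A\hat x-b\|\le\sqrt k/4$.

Run the algorithm $n$ times, cutting off each run at its time bound. Answer ``planted'' if some output is $k$-sparse with residual at most $\sqrt k/4$. Both error probabilities are $o(1)$, contrary to Conjecture~\ref{conj}.
\end{proof}

\subsection{Reweighted $\ell_1$ minimization does not attain the threshold}

The last result adapts to unit-norm columns the examples with one-dimensional kernel of Davies and Gribonval \cite{DG}, who also observed that reweighting can inherit the failures of \eqref{bp}.

\begin{proposition}\label{prop:l1}
For all large $k$, Assumption~\ref{ass} holds with $\delta=0.735$ and $\sigma=0$ for some $(A,b,x)$ such that \eqref{bp} has a unique solution $z\ne x$. For every increasing concave penalty $\psi$ with $0<\psi'_+<\infty$, the vector $z$ is also the unique minimizer of $\sum_i\psi'_+(|z_i|)|v_i|$ subject to $Av=b$. Thus the reweighted iteration started from \eqref{bp} never leaves $z$.
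\end{proposition}
\begin{proof}
Partition $n=7k$ coordinates into sets $S$ and $T$ of sizes $k$ and $6k$. Let $P$ be the orthogonal projection onto the span of $\one_S$ and $\one_T$. Put
\[
q=1+k^{-1/2},\qquad y=(\one_S+q\one_T)/\sqrt{2k},\qquad G_0=I-P+yy^T .
\]
Let $D=(I\circ G_0)^{1/2}=I+O(1/k)$ and $A=G_0^{1/2}D^{-1}$. Put $x=D\one_S$, $z=D\one_T/(6q)$ and $b=Ax$. The kernel of $A$ is spanned by $x-z$, and $\|z\|_1<\|x\|_1$ for large $k$.

The feasible points are $(1-t)x+tz$ with $t\in\R$. Since the supports are disjoint, $z$ is the unique minimizer of any weighted $\ell_1$ norm that is smaller at $z$ than at $x$. This covers both problems, because the weights $\psi'_+(|z_i|)$ are largest on $S$.

Consider a support with $\alpha k$ elements in $S$ and $(2-\alpha)k$ elements in $T$, where $0\le\alpha\le1$. Up to $o(1)$, the nonzero eigenvalues of the corresponding submatrix of $G-I$ are the roots of
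\[
\lambda^2-(\tfrac23-\tfrac56\alpha)\lambda-\tfrac5{12}\alpha(2-\alpha).
\]
Let $\delta_0=(1+\sqrt{61})/12<0.735$. The polynomial is nonpositive at $\lambda=0$. Its value at $-\delta_0$ decreases with $\alpha$ and vanishes at $\alpha=1$. Its value at $\delta_0$ is at least $\delta_0^2-\frac23\delta_0-\frac5{12}(1-\delta_0)^2>0$. Both roots therefore lie in $[-\delta_0,\delta_0]$.
\end{proof}

\end{document}
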